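\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Sharp Fluctuations and Invariance Principles for a Random Walk Among Moving Traps via Correlation Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a random walk on $\Z^d$ conditioned, in the annealed sense, to survive a Poisson system of moving traps up to time $t$. Athreya, Drewitz and Sun proved an invariance principle in $d\ge6$, with a positive diffusion constant for small killing rates, and conjectured extensions to all $d\ge3$ and all killing rates. We settle both questions. For every killing rate and every $d\ge3$ the diffusive limit exists, and it is non-degenerate if and only if $d\ge5$. The fluctuations have exact order $t^{1/4}$ in $d=3$ and $\sqrt{t/\log t}$ in $d=4$. In $d=4$ we also prove an invariance principle on this scale, with an explicit constant, for all but countably many trap densities. The main tool is that the signs of the walk's excursions from a hyperplane form a ferromagnetic Ising model.
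\end{abstract}

\section{Introduction}

How does a diffusing particle behave when it is conditioned to avoid a random field of traps for a long time? For immobile traps there is a detailed theory, see \cite{DV79,Sz98}. For traps that move as independent random walks, the decay of the survival probability was found in \cite{DGRS12}. The conditioned path is known to be sub-diffusive in $d=1$ \cite{ADS17,Oz19}, and to satisfy an invariance principle in $d\ge6$ \cite{ADS24}. This article determines the size of its fluctuations in every transient dimension.

\subsection{Model and Results}

Fix $\alpha,\gamma,\kappa,\rho\in(0,\infty)$. At time $0$, place independent Poisson$(\alpha)$ numbers of traps at the sites of $\Z^d$. The traps move as independent simple symmetric random walks with jump rate $\rho$, and $\xi(s,y)$ counts those at $y$ at time $s$. An independent simple symmetric random walk $X$, with jump rate $\kappa$ and $X_0=0$, is killed at rate $\gamma\xi(s,X_s)$. Its annealed law given survival up to time $t$ is
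\begin{equation}\label{eq:Gibbs}
P_t(X\in\cdot):=\frac1{Z_t}\,\E^X_0\Big[\E^\xi\Big[e^{-\gamma\int_0^t\xi(s,X_s)\dd s}\Big]\one_{\{X\in\cdot\}}\Big],
\end{equation}
where $Z_t$ is the annealed survival probability. We write $E_t$ for the corresponding expectation and $B$ for a standard Brownian motion in $\R^d$. Convergence of paths is in $D([0,1],\R^d)$.

Athreya, Drewitz and Sun \cite[Theorem 1.1]{ADS24} showed that for $d\ge6$ the process $(X_{st}/\sqrt t)_{s\in[0,1]}$ converges under $P_t$ to $\sigma B$, and that $\sigma>0$ if $\gamma$ is small. They conjectured that their theorem extends to $d\ge3$, and that $\sigma>0$ for every $\gamma$. Our first result proves both statements for $d\ge5$, and shows that positivity fails for $d=3,4$, however small $\gamma$ is.

\begin{theorem}[Invariance Principle]\label{T:inv}
Let $d\ge3$ and $\alpha,\gamma,\kappa,\rho\in(0,\infty)$. Under $P_t$, the process $(X_{st}/\sqrt t)_{s\in[0,1]}$ converges in distribution to $\sigma B$ as $t\to\infty$, for a deterministic $\sigma\in[0,\infty)$. Moreover, $\sigma>0$ if and only if $d\ge5$.
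\end{theorem}

The correct scale is given, for $t\ge1$, by
\[
\varphi(t):=\begin{cases}t^{1/4},&d=3,\\ \sqrt{t/\log(et)},&d=4,\\ \sqrt t,&d\ge5.\end{cases}
\]
Throughout, $x_s$ denotes the first coordinate of $X_s$.

\begin{theorem}[Order of Fluctuations]\label{T:order}
Let $d\ge3$ and $\alpha,\gamma,\kappa,\rho\in(0,\infty)$. There is $C<\infty$ such that for all $t\ge1$,
\[
E_t\Big[\sup_{s\le t}|X_s|^4\Big]\le C\varphi(t)^4\qquad\text{and}\qquad \sup_{m\in\Z}P_t(x_t=m)\le \frac C{\varphi(t)}.
\]
As $t\to\infty$, the laws of $(X_{st}/\varphi(t))_{s\in[0,1]}$ are tight, and all limit points have continuous paths.
\end{theorem}

In particular, both $|X_t|$ and $\sup_{s\le t}|X_s|$ lie in $[\varepsilon\varphi(t),\varphi(t)/\varepsilon]$ with probability at least $1-C\varepsilon$ for large $t$.

In the critical dimension we can identify the limit. Let $\lambda(\alpha):=-\lim_{t\to\infty}t^{-1}\log Z_t$ be the annealed Lyapunov exponent, regarded as a function of the trap density. It is concave, and so it is differentiable outside a countable set.

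\begin{theorem}[Critical Dimension]\label{T:four}
Let $d=4$ and $\alpha,\gamma,\kappa,\rho\in(0,\infty)$, and suppose that $\lambda$ is differentiable at $\alpha$. Then $\lambda'(\alpha)>0$, and under $P_t$,
\[
\Big(\sqrt{\frac{\log t}{t}}\,X_{st}\Big)_{s\in[0,1]}\ \Longrightarrow\ \frac{\pi\rho^{3/2}}{4\sqrt\alpha\,\lambda'(\alpha)}\,B\qquad\text{as }t\to\infty.
\]
\end{theorem}

Here is a heuristic explanation of the three regimes. Let $p_r$ be the transition kernel of a trap. The walk gains from meeting the same trap twice, so times $a<b$ attract each other with strength about $p_{b-a}(X_b-X_a)$. For displacements below the diffusive scale this is a penalty of order $|X_b-X_a|^2(b-a)^{-d/2-1}$. Pairs of times at distance of order $t$ therefore charge $R^2t^{1-d/2}$ for a displacement $R$. This exceeds the entropic cost $R^2/t$ when $d=3$. When $d=4$, each of the $\log t$ time scales contributes as much as the entropy.

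Two questions remain open. We do not identify the limit on the scale $t^{1/4}$ in $d=3$, which we expect to be a Gaussian process resembling fractional Brownian motion with Hurst index $1/4$. We also do not know whether the exceptional set of densities in Theorem \ref{T:four} is empty.

\subsection{Novelty and Overview of Proof}

The proof in \cite{ADS24} uses thermodynamic formalism and needs a potential of summable variation, which is not available in $d=3,4$. Our argument is independent of it and has three parts.

\begin{enumerate}[(i)]
\item \emph{Ferromagnetism.} Fold the path along the hyperplane $\{y^1=x_s\}$. Given the folded path, the signs of the excursions form an Ising model with non-negative couplings (Proposition \ref{P:Ising}). Adjacent increments are therefore negatively correlated, by an amount that we can bound from below. A recursion over scales turns this into the upper bound $\varphi(t)$.

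\item \emph{Inserting a jump.} We compute the density of the law obtained by adding one jump at a uniform time, and show that its variance is $O(\varphi(t)^{-2})$ (Proposition \ref{P:score}). This gives the lower bounds, including $\sigma>0$ in $d\ge5$.

\item \emph{Identifying the limit.} In $d\ge5$, tightness and a short mixing argument suffice. In $d=4$, the constants produced by (i) and (ii) turn out to coincide. A Cauchy--Schwarz inequality is then asymptotically an equality, and this forces the limit to be Gaussian.
\end{enumerate}

\subsection{Related Results in the Literature}

The closest earlier work is \cite{ADS24}. The recent article \cite{Ja26} treats the survival probability for inhomogeneous trap densities.

The scales in Theorem \ref{T:order} are those of the discrete Gaussian chain with interaction $|a-b|^{-d/2-1}$, see Garban \cite{Ga23} and Coquille, Dario and Le Ny \cite{CDL24}. Betz, Schmidt and Sellke \cite{BSS25} use the Gaussian correlation inequality to prove sub-diffusive upper bounds for Brownian paths with a long-range pair potential that grows in space. These results do not apply to \eqref{eq:Gibbs}, whose interaction is bounded in space and is not a pair interaction.

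Several ideas used below come from elsewhere. Reflecting a height function about a level to obtain an Ising model is a standard device for random surfaces \cite{Sh05,CP17}, and reflections of particle configurations underlie the cluster algorithm of \cite{DK95}. Part (ii) is an argument of Mermin--Wagner or Cram\'er--Rao type, and the last step in $d=4$ is Stein's characterization of the normal law. Lemma \ref{L:Newman} adapts Newman's covariance inequality \cite{Ne80}. The second bound in \eqref{eq:subadd} is a version of Rio's inequality \cite{Ri09}, and Lemma \ref{L:mix} is a Doeblin argument.

\medskip
\noindent{\bf Layout of the rest of the paper:} Section \ref{S:reform} integrates out the traps, and Section \ref{S:Ising} develops the Ising representation. Theorems \ref{T:order}, \ref{T:inv} and \ref{T:four} are proved in Sections \ref{S:order}, \ref{S:inv} and \ref{S:four}, respectively.

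\section{The energy of a path}\label{S:reform}

In this section we collect identities for the Gibbs weight and bound the number of jumps under $P_t$.

We assume $d\ge3$ from now on. Constants $c,C\in(0,\infty)$ depend only on $d,\alpha,\gamma,\kappa,\rho$ and on any displayed subscripts, and never on $t$. For an interval $I=[a,b]\subset[0,t]$, put
\[
X_I:=X_b-X_a,\qquad x_I:=x_b-x_a,\qquad \osc I:=\sup_{u,v\in I}|X_u-X_v|,
\]
and let $N_I$ be the number of jumps in $I$. We write $\|\cdot\|_q$ for the norm of $L^q(P_t)$, and $\langle\cdot,\cdot\rangle$ for the inner product of $\ell^2(\Z^d)$.

The trap paths form a Poisson process with intensity $\alpha Q$, where $Q:=\sum_y\P^Y_y$. Under $Q$, the position $Y_s$ is distributed according to counting measure. Given $Y_s$, the past and future of $Y$ are independent random walks. For $A\subset[0,t]$ let
\[
L_A:=\int_A\one_{\{Y_r=X_r\}}\dd r,\qquad H_A=H_A(X):=Q\big[1-e^{-\gamma L_A}\big],\qquad H:=H_{[0,t]}.
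\]
The exponential formula for Poisson processes gives ${\rm d}P_t=Z_t^{-1}e^{-\alpha H}\dd\P^X_0$. The energy $H$ is invariant under translations, lattice symmetries and time reversal. Also $0\le H_{A\cup A'}-H_A\le\gamma|A'|$, and for disjoint $A,A'$,
\begin{equation}\label{eq:cross}
0\le H_A+H_{A'}-H_{A\cup A'}=Q\big[(1-e^{-\gamma L_A})(1-e^{-\gamma L_{A'}})\big]\le\gamma^2\int_A\int_{A'}p_{|u-v|}(0)\dd u\dd v.
\end{equation}
Hence $Z_{s+t}\ge Z_sZ_t$, so $\lambda(\alpha)$ exists. It is concave by H\"older's inequality.

Following \cite[Section 2.1]{DGRS12}, define
\begin{gather*}
h^-_s(y):=Q\big[1-e^{-\gamma L_{[0,s]}}\,\big|\,Y_s=y\big],\qquad h^+_s(y):=Q\big[1-e^{-\gamma L_{[s,t]}}\,\big|\,Y_s=y\big],\\
w^\pm_s:=\gamma\big(1-h_s^\pm(X_s)\big).
\end{gather*}
By Jensen's inequality and transience, $c\le w^\pm_s\le\gamma$. From $1-e^{-\gamma L_{[0,s]}}=\gamma\int_0^s\one_{\{Y_a=X_a\}}e^{-\gamma L_{[0,a]}}\dd a$ and its time reversal, we get
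\begin{equation}\label{eq:h}
h^-_s(y)=\int_0^sw^-_a\,p_{s-a}(y-X_a)\dd a,\qquad h^+_s(y)=\int_s^tw^+_b\,p_{b-s}(y-X_b)\dd b.
\end{equation}
Summing over $y$ gives $H_{[0,s]}=\int_0^sw_a^-\dd a$ and $H_{[s,t]}=\int_s^tw_b^+\dd b$. The Markov property yields, for $a\le b$,
\begin{equation}\label{eq:split}
H_{[0,a]\cup[b,t]}=H_{[0,a]}+H_{[b,t]}-\langle h_a^-,p_{b-a}*h_b^+\rangle.
\end{equation}
On $[-\pi,\pi]^d$ we have $\hat p_r(k)=e^{-r\omega(k)}$ with $\omega(k)=\frac\rho d\sum_i(1-\cos k_i)\asymp|k|^2$. Thus \eqref{eq:h} gives, for every path,
\begin{equation}\label{eq:Fourier}
|\hat h^\pm_s(k)|\le\gamma/\omega(k).
\end{equation}

\begin{lemma}\label{L:jumps}
For every interval $I\subset[0,t]$, we have $E_t[2^{N_I}]\le e^{C|I|}$.
\end{lemma}

\begin{proof}
Let $I=[a,b]$ and $\ell=b-a$. Let $X'$ be the path on $[0,t+\ell]$ that follows $X$, but runs through $I$ at half speed. Switching off the interaction during the slowed part lowers the energy of $X'$ by at most $2\gamma\ell$. By \eqref{eq:split} and \eqref{eq:Fourier}, what remains differs from $H_{[0,t]\setminus I}(X)$ by at most
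\[
|\langle h_a^-,(p_\ell-p_{2\ell})*h_b^+\rangle|\le C\int\omega(k)^{-2}\,\ell\,\omega(k)\dd k\le C\ell.
\]
So $H_{[0,t+\ell]}(X')\le H(X)+C\ell$. Reweighting $\P_0^X$ by $2^{N_I}e^{-\kappa\ell}$ doubles the jump rate in $I$, which makes $X'$ a walk with rate $\kappa$. Therefore
\[
Z_t\ge Z_{t+\ell}=\E_0^X\big[2^{N_I}e^{-\kappa\ell}e^{-\alpha H_{[0,t+\ell]}(X')}\big]\ge e^{-C\ell}Z_t\,E_t[2^{N_I}].\qedhere
\]
\end{proof}

\section{An Ising model for the excursion signs}\label{S:Ising}

We first identify the law of the excursion signs and estimate its couplings. We then deduce correlation inequalities for the increments of $X$.

We use two classical facts about the measure proportional to $\exp\{\sum_AJ_A\epsilon_A\}$ on $\{\pm1\}^n$, where $\epsilon_A=\prod_{i\in A}\epsilon_i$ and all $J_A\ge0$.
\begin{itemize}
\item (GKS, \cite{KS68}) The mean of each $\epsilon_{A}$ is non-decreasing in every coupling. In particular, the mean of $\epsilon_i\epsilon_{i'}$ is at least $\tanh J_{\{i,i'\}}$.
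\item (FKG, \cite{FKG71}) If only pair couplings are present, then non-decreasing functions are non-negatively correlated.
\end{itemize}

\subsection{The couplings}\label{S:coupling}

Fix $s\in[0,t]$, and in this subsection translate space so that $X_s=0$. For $y\in\Z^d$ let $\bar y:=(|y^1|,y^2,\dots,y^d)$. The \emph{excursions} $\mathsf e_i$ of $X$ are the maximal subintervals of $[0,t]$ on which $x\ne0$, and $\epsilon_i$ is the sign of $x$ on $\mathsf e_i$. Define the excursions $\mathsf f_j$ and signs $\eta_j$ of a trap $Y$ in the same way. Under $\P^X_0$, the signs $\epsilon_i$ are independent and uniform given the folded path $\bar X$. The same holds for the $\eta_j$ under $Q$, given $\bar Y$.

Let $\bar L_A:=\int_A\one_{\{\bar Y_r=\bar X_r\}}\dd r$, and define $\bar w^\pm$ as $w^\pm$ with $\bar L$ in place of $L$. Let $p^+$ be the kernel of a trap killed on $\{y^1=0\}$. Suppose that $\mathsf e_i$ precedes $\mathsf e_{i'}$, and let $G$ be the time interval between them. For $a\in\mathsf e_i$ and $b\in\mathsf e_{i'}$, put
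\[
\psi(a,b):=\frac\alpha2\,\bar w^-_a\,\bar w^+_b\,p^+_{b-a}(\bar X_a,\bar X_b)\,\E^{\rm br}\big[e^{-\gamma\bar L_G}\big].
\]
Under $\P^{\rm br}$, the trap is a bridge from $(a,\bar X_a)$ to $(b,\bar X_b)$ conditioned to stay in $\{y^1>0\}$.

\begin{proposition}\label{P:Ising}
Under $P_t$ and given $\bar X$, the law of $(\epsilon_i)$ is proportional to $\exp\{\sum_AJ_A\epsilon_A\}$, with couplings $J_A=J_A(\bar X)\ge0$. If $\mathsf e_i$ precedes $\mathsf e_{i'}$, then
\begin{equation}\label{eq:J}
J_{\{i,i'\}}\ge\int_{\mathsf e_i}\int_{\mathsf e_{i'}}\psi(a,b)\dd b\dd a.
\end{equation}
\end{proposition}

\begin{proof}
Let $L_{ij}:=\bar L_{\mathsf e_i\cap\mathsf f_j}$ and $u_{ij}:=\frac12(1-e^{-\gamma L_{ij}})$. Let $L_0$ be the collision time of $X$ and $Y$ on the hyperplane. Then
\begin{equation}\label{eq:product}
e^{-\gamma L_{[0,t]}}=e^{-\gamma L_0}\prod_{i,j}e^{-\gamma L_{ij}(1+\epsilon_i\eta_j)/2}=e^{-\gamma L_0}\prod_{i,j}\big(1-u_{ij}-u_{ij}\epsilon_i\eta_j\big).
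\end{equation}
Expand the product and average over $\eta$. A term survives only if each $\eta_j$ occurs an even number of times, and then its coefficient is non-negative. Now integrate over $\bar Y$ on the set $\{\bar L_{[0,t]}>0\}$, which has finite measure. This shows that $-\alpha H$ is a polynomial in $\epsilon$ whose non-constant coefficients are non-negative.

For the coefficient of $\epsilon_i\epsilon_{i'}$, keep only the terms that use the two factors $\epsilon_i\eta_j$ and $\epsilon_{i'}\eta_j$ for a single $j$. Since $1-u_{kl}\ge e^{-\gamma L_{kl}}$,
\[
J_{\{i,i'\}}\ge\frac\alpha4\,Q\Big[\sum_j(1-e^{-\gamma L_{ij}})(1-e^{-\gamma L_{i'j}})\,e^{-\gamma(\bar L_{[0,t]}-L_{ij}-L_{i'j})}\Big].
\]
Write
\[
1-e^{-\gamma L_{ij}}=\gamma\int_{\mathsf e_i\cap\mathsf f_j}\one_{\{\bar Y_a=\bar X_a\}}\exp\{-\gamma\bar L_{\mathsf e_i\cap\mathsf f_j\cap[0,a]}\}\dd a,
\]
and write $1-e^{-\gamma L_{i'j}}$ likewise, with $b$ and $[b,t]$ in place of $a$ and $[0,a]$. The exponentials combine to $\exp\{-\gamma\bar L_{[0,a]\cup G\cup[b,t]}\}$. The sum over $j$ becomes the condition that $Y$ avoids the hyperplane during $[a,b]$. The Markov property at $a$ and $b$, with a factor $2$ for the two half-spaces, gives \eqref{eq:J}.
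\end{proof}

\begin{lemma}\label{L:psi}
Let $a,b$ be as above and $T:=b-a$.
\begin{enumerate}[a)]
\item If $T\ge1$ and $|X_a|,|X_b|\le K\sqrt T$, then $\psi(a,b)\ge c_K|x_ax_b|\,T^{-d/2-1}$.
\item Let $d=4$. Suppose that $|X_a|,|X_b|=o(\sqrt T)$, and that $|x_a|$, $|x_b|$ and the distances of $a$ and $b$ from the endpoints of their excursions all tend to infinity. Then
\[
\psi(a,b)=(1+o(1))\frac{16\alpha}{\pi^2\rho^3}\,w_a^-w_b^+\,|x_ax_b|\,T^{-3}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The coordinates of a trap are independent. Let $\mathsf p_r$ be the kernel of one of them. For $r\ge1$, the local central limit theorem \cite[Chapter 2]{LL10} gives $\mathsf p_r(m)\le Cr^{-1/2}$ and $m^2\mathsf p_r(m)\le Cr^{1/2}$ for all $m$, and $\mathsf p_r(m)\ge c_Kr^{-1/2}$ for $|m|\le2K\sqrt r$. Differentiating the generating function gives $\mathsf p_r(m-1)-\mathsf p_r(m+1)=\frac{2dm}{\rho r}\mathsf p_r(m)$. So for $u,v\ge1$ the killed kernel is
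\begin{equation}\label{eq:killed}
\mathsf p_r^+(u,v)=\mathsf p_r(u-v)-\mathsf p_r(u+v)=\frac{2d}{\rho r}\sum_m m\,\mathsf p_r(m).
\end{equation}
Here $m$ runs from $|u-v|+1$ to $u+v-1$ in steps of two, and these values of $m$ sum to $uv$. It follows that
\begin{equation}\label{eq:plower}
p_T^+(\bar X_a,\bar X_b)\ge c_K|x_ax_b|\,T^{-d/2-1}.
\end{equation}
It also follows that, for $r\ge1$,
\[
\mathsf p_r^+(u,v)\le Cuv\,r^{-3/2}\qquad\text{and}\qquad (v/u)\,\mathsf p^+_r(u,v)\le Cr^{-1/2}.
\]
The last bound is clear for $v\le2u$. For $v>2u$, all $m$ in \eqref{eq:killed} exceed $v/2$, and we use the bound on $m^2\mathsf p_r(m)$.

For $1\le r\le T/2$, the first coordinate of the bridge is at a given $z$ at time $a+r$ with probability
\[
\frac{\mathsf p^+_r(|x_a|,z)\,\mathsf p^+_{T-r}(z,|x_b|)}{\mathsf p_T^+(|x_a|,|x_b|)}\le C_K\frac z{|x_a|}\,\mathsf p^+_r(|x_a|,z)\le C_Kr^{-1/2}.
\]
The other coordinates are unconstrained bridges and obey the same bound. By symmetry in $a$ and $b$,
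\begin{equation}\label{eq:bridge}
\E^{\rm br}[\bar L_G]\le C_K\int_G\big(1+(r-a)\wedge(b-r)\big)^{-d/2}\dd r\le C_K.
\end{equation}
Jensen's inequality also gives $\bar w^\pm\ge\gamma\exp\{-2\gamma\int_0^\infty p_r(0)\dd r\}$. Together with \eqref{eq:plower} and \eqref{eq:bridge}, this proves a).

In the setting of b), the integral in \eqref{eq:bridge} tends to $0$. By \eqref{eq:killed} and the local central limit theorem,
\[
p_T^+(\bar X_a,\bar X_b)\sim\frac{8|x_ax_b|}{\rho T}\cdot\frac4{\pi^2\rho^2T^2}.
\]
Finally, let $\tilde X$ be the mirror image of $X$. Then $0\le w_a^--\bar w_a^-\le\gamma^2\int_0^ap_r(X_a-\tilde X_{a-r})\dd r$. This tends to $0$ by dominated convergence, because $|X_a-\tilde X_{a-r}|\ge|x_a|$ as long as $a-r\in\mathsf e_i$. The same applies to $w_b^+$.
\end{proof}

\subsection{Correlation inequalities for the increments}

For $a<s<b$ in $[0,t]$, put $U:=x_s-x_a$ and $V:=x_b-x_s$, and fold the path at the level $x_s$. If $UV\ne0$, then $a$ and $b$ lie in different excursions, and the sign of $UV$ is minus the product of their signs. Let $J$ be the pair coupling of these two excursions, and set $J:=0$ if $UV=0$. Proposition \ref{P:Ising} and GKS give
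\begin{equation}\label{eq:neg}
E_t[U^jV^k]\le0\ \ (j,k\text{ odd}),\qquad -E_t[UV]\ge E_t\big[|UV|\tanh J\big],\qquad P_t(UV>0\,|\,\bar X)\le e^{-2J}.
\end{equation}
In particular $E_t(U+V)^4\le E_t[U^4+6U^2V^2+V^4]\le(\|U\|_4^2+3\|V\|_4^2)^2$. By induction, for any partition of $I$ into intervals $I_i$,
\begin{equation}\label{eq:subadd}
E_tx_I^2\le\sum_iE_tx_{I_i}^2,\qquad \|x_I\|_4^2\le3\sum_i\|x_{I_i}\|_4^2.
\end{equation}

\begin{corollary}\label{C:good}
Let $\delta\in(0,\frac14]$, $K\ge1$ and $\ell\ge1/\delta$. Suppose that $b-a\le\ell$ and $s-a,\,b-s\ge2\delta\ell$. Put $O:=\osc[a,a+\delta\ell]\vee\osc[b-\delta\ell,b]$ and
\[
\mathcal G:=\big\{|U|\wedge|V|>2O,\ \osc[a,b]\le K\sqrt\ell\big\}.
\]
Then $J\ge c_{\delta,K}|UV|\,\ell^{1-d/2}$ on $\mathcal G$.
\end{corollary}

\begin{proof}
On $\mathcal G$ we have $|x-x_s|\ge|U|/2>0$ throughout $[a,a+\delta\ell]$, and $|x-x_s|\ge|V|/2>0$ throughout $[b-\delta\ell,b]$. Restrict \eqref{eq:J} to these two intervals and apply Lemma \ref{L:psi} a).
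\end{proof}

The next lemma is needed only in Section \ref{S:four}.

\begin{lemma}\label{L:Newman}
Let $f:\R^n\to\R$ be $1$-Lipschitz in each coordinate, and let $s,b,a_1,\dots,a_n\in[0,t]$. Then
\[
\big|E_t\big[(x_b-x_s)f(x_{a_1}-x_s,\dots,x_{a_n}-x_s)\big]\big|\le\sum_{i=1}^nE_t\big[(x_b-x_s)(x_{a_i}-x_s)\big].
\]
\end{lemma}

\begin{proof}
The measure $P_t$ is a marginal of the joint law of walk and traps, weighted by $\exp\{-\gamma\int_0^t\xi(r,X_r)\dd r\}$. Condition this joint law on the folded walk and on all folded traps. Only finitely many folded traps meet $\bar X$. By the middle expression in \eqref{eq:product}, the signs $\epsilon_i$ and the reversed signs $-\eta_j$ of these traps form a ferromagnet with pair couplings only. Each spin has mean zero. By FKG, $x_b-x_s$ is non-negatively correlated with both of the non-decreasing functions $\sum_i(x_{a_i}-x_s)\pm f$.
\end{proof}

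\section{Proof of Theorem \ref{T:order}}\label{S:order}

We state two propositions and deduce the theorem from them. They are proved in Sections \ref{S:upper} and \ref{S:score}. Put $q:=8$ if $d=3$, and $q:=4$ if $d\ge4$.

\begin{proposition}\label{P:upper}
For every interval $I\subset[0,t]$ with $|I|\ge1$, we have $\|\osc I\|_q\le C\varphi(|I|)$.
\end{proposition}

For a unit vector $e\in\Z^d$, let $T_s^eX:=X+e\one_{[s,t]}$ be the path with an extra jump at time $s$.

\begin{proposition}\label{P:score}
For every interval $I\subset[0,t]$ with $|I|\ge1$ and every unit vector $e$, there is a random variable $W=W_{I,e}$ such that
\begin{equation}\label{eq:IBP}
E_t[WF(X)]=\frac1{|I|}\int_IE_t[F(T_s^eX)]\dd s
\end{equation}
for all $F$ that are bounded by a polynomial in $N_{[0,t]}$, and $\Var_t(W)\le C\varphi(|I|)^{-2}$.
\end{proposition}

Taking $F=1$ and $F=e\cdot X_I$ gives $E_tW=1$ and $E_t[(W-1)\,e\cdot X_I]=1$. By Cauchy--Schwarz,
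\begin{equation}\label{eq:varlower}
E_tx_I^2\ge c\,\varphi(|I|)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:order}]
The moment bound is contained in Proposition \ref{P:upper}. With $I=[0,t]$, $e=e_1$ and $F=\one_{\{x_t>m\}}$, identity \eqref{eq:IBP} gives
\[
P_t(x_t=m)=E_t[(W-1)F]\le C/\varphi(t).
\]
For tightness, split $[0,t]$ into $n$ equal intervals $I_j$. By Proposition \ref{P:upper},
\[
\limsup_{t\to\infty}P_t\Big(\max_j\osc I_j>\varepsilon\varphi(t)\Big)\le C\varepsilon^{-q}\,n\lim_{t\to\infty}\Big(\frac{\varphi(t/n)}{\varphi(t)}\Big)^q=\frac{C}{\varepsilon^qn}.
\]
This gives tightness and the continuity of all limit points.
\end{proof}

\subsection{Proof of Proposition \ref{P:upper}}\label{S:upper}

Fix $t\ge1$ and let
\[
M:=1\vee\sup\big\{\|x_I\|_q/\varphi(|I|):I\subset[0,t],\ |I|\ge1\big\}.
\]
This is finite by Lemma \ref{L:jumps}. In view of the next lemma, it suffices to bound $M$ independently of $t$.

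\begin{lemma}\label{L:osc}
For $|I|=\ell\ge1$ and $K\ge1$,
\[
\|\osc I\|_q\le CM\varphi(\ell),\qquad E_t\big[(\osc I)^q;\ \osc I>K\sqrt\ell\,\big]\le CK^{-2}M^q\varphi(\ell)^q.
\]
\end{lemma}

\begin{proof}
Bisect $I$ repeatedly until the pieces have length in $[1,2)$, and bound the oscillation on each final piece by its number of jumps. By Lemma \ref{L:jumps} and symmetry between the coordinates, for $q'\in\{q,q+2\}$,
\begin{equation}\label{eq:chain}
\|\osc I\|_{q'}\le C\sum_{0\le n\le\log_2\ell}2^{n/q'}\sup_{I'\subset I,\,|I'|=2^{-n}\ell}\|x_{I'}\|_{q'}+C\ell^{1/q'}.
\end{equation}
In this range of $n$ we have $\varphi(2^{-n}\ell)\le C2^{-n\theta}\varphi(\ell)$, with $\theta=\frac14$ for $d=3$ and $\theta=\frac13$ for $d\ge4$. Since $\theta>1/q$, the first bound follows.

Next, partition $I$ into intervals $I_i$, add their increments one at a time, and drop the odd terms of the binomial expansion by \eqref{eq:neg}. This gives $E_tx_I^{q+2}\le CE_t[(\osc I)^q\sum_ix_{I_i}^2]$. Letting the mesh tend to $0$,
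\[
E_tx_I^{q+2}\le CE_t[(\osc I)^qN_I]\le C\ell\,E_t(\osc I)^q+C\le C\ell\,M^q\varphi(\ell)^q.
\]
In the second step we used that $E_t[N_I^{q+1};N_I>C\ell]\le C$ for large $C$, by Lemma \ref{L:jumps}. Inserting this estimate in \eqref{eq:chain} with $q'=q+2$ gives $E_t(\osc I)^{q+2}\le C\ell M^q\varphi(\ell)^q$, which implies the second bound.
\end{proof}

\medskip\noindent{\bf The case $d\ge5$.} Partition $I$ into pieces of length in $[1,2)$. Then \eqref{eq:subadd} and Lemma \ref{L:jumps} give $M\le C$.

\medskip\noindent{\bf The case $d=3$.} Let $I=[a,b]$ have length $\ell\ge1/\delta$ and midpoint $s$, and use the notation of Corollary \ref{C:good}. With $R:=|U|\wedge|V|$,
\[
|x_I|\le|U|\vee|V|+R\one_{\{UV>0\}}\le|U|\vee|V|+2O+(\osc I)\one_{\{\osc I>K\sqrt\ell\}}+R\one_{\mathcal G\cap\{UV>0\}}.
\]
The first term has $L^8$ norm at most $2^{1/8}M(\ell/2)^{1/4}=2^{-1/8}M\ell^{1/4}$. By Lemma \ref{L:osc}, the next two have norms at most $C\delta^{1/4}M\ell^{1/4}$ and $CK^{-1/4}M\ell^{1/4}$. For the last term, note that $\mathcal G$ is contained in $\{J\ge c_{\delta,K}R^2/\sqrt\ell\}$, and that this event and $R$ are functions of $\bar X$. By \eqref{eq:neg},
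\[
E_t\big[R^8;\ \mathcal G,\ UV>0\big]\le E_t\big[R^8e^{-2c_{\delta,K}R^2/\sqrt\ell}\big]\le C_{\delta,K}\,\ell^2.
\]
Intervals shorter than $1/\delta$ are covered by Lemma \ref{L:jumps}. Hence
\[
M\le\big(2^{-1/8}+C\delta^{1/4}+CK^{-1/4}\big)M+C_{\delta,K}.
\]
Choosing $\delta$ small and $K$ large bounds $M$.

\medskip\noindent{\bf The case $d=4$.} We will use repeatedly that
\begin{equation}\label{eq:phi}
\varphi(\ell')^2\le2(\ell'/\ell)\,\varphi(\ell)^2\qquad\text{for }\sqrt\ell\le\ell'\le\ell.
\end{equation}
Fix an integer $m\ge2$, and $\delta\le1/(2m)$ and $K\ge1$. Let $I$ have length $\ell\ge\delta^{-2}$, and cut it into $m$ equal parts. Let $V_1,\dots,V_m$ be the increments of $x$ over these parts, and $U_j:=V_1+\dots+V_{j-1}$. The defect in subadditivity is
\[
\Gamma(I):=\sum_jE_tV_j^2-E_tx_I^2=-2\sum_jE_t[U_jV_j].
\]
Apply Corollary \ref{C:good} to each pair $(U_j,V_j)$ with $j\ge2$, and call the resulting event $\mathcal G_j$. On $\mathcal G_j$ we have $|U_jV_j|\le K^2\ell$, and so $\tanh J\ge c_{\delta,K}|U_jV_j|/\ell$. By \eqref{eq:neg},
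\[
\sum_jE_t[U_j^2V_j^2;\mathcal G_j]\le C_{\delta,K}\,\ell\,\Gamma(I).
\]
Off $\mathcal G_j$, we have $U_j^2V_j^2\le4O^2(\osc I)^2+(\osc I)^4\one_{\{\osc I>K\sqrt\ell\}}$. By Lemma \ref{L:osc} and \eqref{eq:phi}, this has mean at most $C(\delta+K^{-2})M^4\varphi(\ell)^4$. Also $\sum_jE_tV_j^4\le4m^{-1}M^4\varphi(\ell)^4$. Since $E_tx_I^4\le\sum_jE_t[6U_j^2V_j^2+V_j^4]$ by \eqref{eq:neg}, we obtain
\begin{equation}\label{eq:local}
E_tx_I^4\le C_{\delta,K}\,\ell\,\Gamma(I)+\varepsilon M^4\varphi(\ell)^4,\qquad \varepsilon:=C\big(m^{-1}+m\delta+mK^{-2}\big).
\end{equation}
Fix $m$, and then $\delta$ and $K$, so that $\varepsilon\le1/72$. They are treated as constants from here on.

Now let $I$ have length $T\ge\delta^{-4}$. Let $\mathcal P_n$ be its partition into $m^n$ equal parts, for $0\le n\le n_0:=\lfloor\log T/(2\log m)\rfloor$. All these parts have length at least $\sqrt T$. By \eqref{eq:subadd}, \eqref{eq:local} and \eqref{eq:phi},
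\[
E_tx_I^4\le9m^n\sum_{I'\in\mathcal P_n}E_tx_{I'}^4\le CT\sum_{I'\in\mathcal P_n}\Gamma(I')+\tfrac12M^4\varphi(T)^4.
\]
The defects telescope:
\[
\sum_{n<n_0}\sum_{I'\in\mathcal P_n}\Gamma(I')\le\sum_{I'\in\mathcal P_{n_0}}E_tx_{I'}^2\le2M^2\varphi(T)^2.
\]
Average over $n<n_0$ and use $T/n_0\le C\varphi(T)^2$. This gives $E_tx_I^4\le(CM^2+\frac12M^4)\varphi(T)^4$. Shorter intervals are covered by Lemma \ref{L:jumps}. Thus $M^4\le CM^2+\frac12M^4$, and $M\le C$. \qed

\subsection{Proof of Proposition \ref{P:score}}\label{S:score}

Write $\ell=|I|$ and $T_s=T_s^e$. Under $\P^X_0$, the times of the jumps in direction $e$ form a Poisson process $\mathcal N$ of rate $\kappa':=\kappa/(2d)$. Define
\[
W:=\frac1{\kappa'\ell}\sum_{s\in\mathcal N\cap I}\exp\big\{\alpha H(X)-\alpha H(T_s^{-1}X)\big\}.
\]
The Mecke equation \cite[Chapter 4]{LP17} reads $\E^X_0\sum_{s\in\mathcal N}f(s,X)=\kappa'\int\E^X_0f(s,T_sX)\dd s$. It gives \eqref{eq:IBP} at once. Applying it also to pairs of points,
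\begin{equation}\label{eq:varW}
\Var_t(W)=\frac1{\kappa'\ell^2}\int_IE_t\big[e^{\alpha\Delta^e_s}\big]\dd s+\frac1{\ell^2}\int_I\int_IE_t\big[e^{\alpha\Delta_{a,b}}-1\big]\dd a\dd b,
\end{equation}
where
\[
\Delta_s^e:=H(T_s^eX)-H(X),\qquad\Delta_{a,b}:=H(T_aT_bX)-H(T_aX)-H(T_bX)+H(X).
\]

Let $\tau_ef:=f(\cdot-e)$. By \eqref{eq:split}, $\Delta_s^e=\langle h_s^-,(1-\tau_e)h_s^+\rangle$. By \eqref{eq:Fourier},
\[
\Delta^e_s+\Delta^{-e}_s=\langle h_s^-,(2-\tau_e-\tau_{-e})h_s^+\rangle\le C\int|k|^{-2}\dd k\le C.
\]
By the Mecke equation, $\kappa'\int_IE_t[e^{-\alpha\Delta_s^{-e}}]\dd s$ is the mean number of jumps in direction $-e$ during $I$. This is at most $C\ell$ by Lemma \ref{L:jumps}. So the first term in \eqref{eq:varW} is at most $C/\ell$.

For the second term, let $a<b$ and $r:=b-a$. Let $g(y,z):=Q[e^{-\gamma L_{[a,b]}};Y_b=z\,|\,Y_a=y]$, viewed as an operator. The Markov property gives
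\[
H=H_{[a,b]}+\langle h_a^-,g1\rangle+\langle1,gh_b^+\rangle-\langle h_a^-,gh_b^+\rangle.
\]
Up to a global translation, $T_a$ moves the path before time $a$ by $-e$, while $T_b$ moves the path after time $b$ by $e$. Only the last term is affected by both. Hence
\[
\Delta_{a,b}=-\langle f^-,gf^+\rangle,\qquad f^-:=(\tau_{-e}-1)h_a^-,\quad f^+:=(\tau_e-1)h_b^+.
\]
By \eqref{eq:Fourier},
\[
\sup_y|(p_u*f^\pm)(y)|\le C\int|k|^{-1}e^{-u\omega(k)}\dd k\le C\vartheta(u),\qquad\vartheta(u):=(1+u)^{(1-d)/2}.
\]
Also $p_u(0)\le C\vartheta(u)$. We insert the identity
\[
e^{-\gamma L_{[a,b]}}=1-\gamma\int_a^b\one_{\{Y_u=X_u\}}\dd u+\gamma^2\iint_{a<u<v<b}\one_{\{Y_u=X_u,\,Y_v=X_v\}}e^{-\gamma L_{[u,v]}}\dd u\dd v
\]
into the definition of $g$. With convolutions taken on $[0,\infty)$, we find
\[
|\langle f^-,gf^+\rangle-\langle f^-,p_r*f^+\rangle|\le C(\vartheta*\vartheta+\vartheta*\vartheta*\vartheta)(r)\le C\vartheta(r)\log^2(2+r).
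\]
Expanding $\langle f^-,p_r*f^+\rangle$ by \eqref{eq:h} and taking Fourier transforms, we conclude that
\begin{equation}\label{eq:Delta}
|\Delta_{a,b}|\le\int_0^a\int_b^tw^-_{a'}w^+_{b'}D_{b'-a'}\dd b'\dd a'+C\vartheta(r)\log^2(2+r),
\end{equation}
where
\[
D_u:=\int|1-e^{{\rm i}k_1}|^2e^{-u\omega(k)}\frac{{\rm d}k}{(2\pi)^d}\le C(1+u)^{-d/2-1}.
\]
Therefore $|\Delta_{a,b}|\le C(1+r)^{1-d/2}$ for every path. Finally, \eqref{eq:varW} gives
\[
\Var_t(W)\le\frac C\ell\int_0^\ell(1+r)^{1-d/2}\dd r\le C\varphi(\ell)^{-2}.\tag*{\qed}
\]

\section{Proof of Theorem \ref{T:inv}}\label{S:inv}

For $d=3,4$, the theorem holds with $\sigma=0$ by Theorem \ref{T:order}. For $d\ge5$ we already have tightness, and it remains to prove that the walk forgets its past.

A \emph{past} $\mathsf a$ is a path of finite, possibly zero, duration, translated so that it ends at the origin. Let $h^{\mathsf a}$ be its function $h^-$ at the terminal time. Let $P_u^{\mathsf a}$ be the probability measure proportional to $\exp\{\alpha\langle h^{\mathsf a},h_0^+\rangle\}P_u$. By \eqref{eq:split}, under $P_u^{\mathsf a}$ and given an initial segment $\mathsf z$ of duration $n$, the remaining increments have law $P^{\mathsf{az}}_{u-n}$. The empty past gives $P_u$.

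\begin{lemma}\label{L:mix}
Let $d\ge5$, and put $\mu(m):=\sup|P_u^{\mathsf a}(A)-P_u^{\mathsf b}(A)|$. The supremum is over $u\ge m$, pasts $\mathsf a,\mathsf b$, and events $A$ determined by the increments in $[m,u]$. Then $\mu(m)\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:h}, $0\le\langle h^{\mathsf a},h_0^+\rangle\le\gamma^2\int_0^\infty\!\int_0^\infty p_{r+r'}(0)\dd r\dd r'\le C$. So $P_u^{\mathsf a}\ge cP_u$, and $P_u^{\mathsf a}$ and $P_u^{\mathsf b}$ are within $1-c$ in total variation. If $\mathsf z$ has duration $n\ge1$, then in the same way
\[
0\le\langle h^{\mathsf{az}}-h^{\mathsf z},h_0^+\rangle\le\gamma^2\int_n^\infty\!\!\int_0^\infty p_{r+r'}(0)\dd r\dd r'\le Cn^{2-d/2}.
\]
So $P_u^{\mathsf{az}}$ and $P_u^{\mathsf{bz}}$ are within $Cn^{2-d/2}$ in total variation. Let $A$ depend on the increments after time $n+m$, and let $A'$ be its shift by $n$. Conditioning on the first segment $\mathsf z$ of duration $n$,
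\[
P_u^{\mathsf a}(A)-P_u^{\mathsf b}(A)=\int\big(P^{\mathsf{az}}_{u-n}-P^{\mathsf{bz}}_{u-n}\big)(A')\,P_u^{\mathsf a}({\rm d}\mathsf z)+\int P^{\mathsf{bz}}_{u-n}(A')\,\big(P_u^{\mathsf a}-P_u^{\mathsf b}\big)({\rm d}\mathsf z).
\]
The last integrand varies by at most $\mu(m)$. Hence $\mu(n+m)\le Cn^{2-d/2}+(1-c)\mu(m)$. As $\mu$ is non-increasing, its limit is at most $Cn^{2-d/2}/c$ for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inv} for $d\ge5$]
Let $I=[a,b]\subset[0,t]$ have large length $\ell$, and put $m=\sqrt\ell$. Apply Lemma \ref{L:mix} once forwards and once to the time reversal. It shows that the law of $x_{[a+m,b-m]}$ under $P_t$ is within $2\mu(m)$, in total variation, of the law of $x_{[m,\ell-m]}$ under $P_\ell$. With the fourth moment bound of Proposition \ref{P:upper}, this gives
\[
E_tx_I^2=E_\ell x_\ell^2+o(\ell),
\]
uniformly in $t$ and in the position of $I$. By \eqref{eq:subadd}, $\limsup_tE_tx_t^2/t\le E_\ell x_\ell^2/\ell+o(1)$ as $\ell\to\infty$. So $\sigma^2:=\lim_\ell E_\ell x_\ell^2/\ell$ exists, and $\sigma^2>0$ by \eqref{eq:varlower}.

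Consider any limit point of $(X_{st}/\sqrt t)_{s\in[0,1]}$. It is continuous by Theorem \ref{T:order}. By Lemma \ref{L:mix}, its increments over separated intervals are independent, and by continuity this extends to adjacent intervals. By uniform integrability and lattice symmetry, an increment over an interval of length $u$ has mean zero and covariance $\sigma^2u\,{\rm Id}$. L\'evy's characterization shows that the limit point is $\sigma B$.
\end{proof}

\section{Proof of Theorem \ref{T:four}}\label{S:four}

In this section $d=4$ and $\lambda$ is differentiable at $\alpha$. Since $H\ge ct$, we have $\lambda':=\lambda'(\alpha)>0$. Put
\[
\beta:=\frac{16\alpha\lambda'^2}{\pi^2\rho^3}.
\]
The theorem follows from sharp versions of the two estimates in Section \ref{S:order}. In both, $o(1)$ refers to $|I|\to\infty$, uniformly in $t$ and in the position of $I\subset[0,t]$.

\begin{proposition}\label{P:sharpW}
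$\Var_t(W_{I,e})\le(\beta+o(1))\,\varphi(|I|)^{-2}$.
\end{proposition}

\begin{proposition}\label{P:sharpX}
$E_tx_I^2\le(\beta^{-1}+o(1))\,\varphi(|I|)^2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:four}]
Let $I_1,\dots,I_n$ be disjoint intervals obtained by dilating fixed subintervals of $[0,1]$ by $t$. Put $\varphi_j:=\varphi(|I_j|)$, $S_{ji}:=e_i\cdot X_{I_j}/\varphi_j$ and $R_{ji}:=\varphi_j(W_{I_j,e_i}-1)$. We have $E_t[R_{ji}S_{ji}]=1$ by \eqref{eq:IBP}, so the two propositions give
\[
E_t(R_{ji}-\beta S_{ji})^2\le\beta-2\beta+\beta+o(1)=o(1).
\]
For $F:=\exp\{{\rm i}\sum\theta_{ji}S_{ji}\}$, identity \eqref{eq:IBP} reads $E_t[R_{ji}F]=\varphi_j(e^{{\rm i}\theta_{ji}/\varphi_j}-1)E_tF$. Hence
\[
\beta E_t[S_{ji}F]={\rm i}\theta_{ji}E_tF+o(1).
\]
The $S_{ji}$ are bounded in $L^2$, so the characteristic function $\Phi$ of any limit point of $(S_{ji})$ satisfies $\beta\,\partial\Phi/\partial\theta_{ji}=-\theta_{ji}\Phi$. Thus the $S_{ji}$ converge to independent centered normal variables with variance $1/\beta$. Since $\varphi(ut)\sim\sqrt{ut/\log t}$, the finite-dimensional distributions converge to those of $\beta^{-1/2}B$. Theorem \ref{T:order} supplies tightness.
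\end{proof}

\subsection{Proof of Proposition \ref{P:sharpW}}

The differentiability of $\lambda$ enters through the following law of large numbers.

\begin{lemma}\label{L:LLN}
$E_t\big||I|^{-1}\int_Iw^\pm_s\dd s-\lambda'\big|\to0$ as $|I|\to\infty$, uniformly in $t$ and in the position of $I$.
\end{lemma}

\begin{proof}
Let $I=[a,b]$ have large length $\ell$. We have $\int_Iw^-=H_{[0,b]}-H_{[0,a]}$, so \eqref{eq:cross} gives $\int_Iw^-=H_I+O(\log\ell)$. The same holds for $w^+$. Since $H_I/\ell$ is bounded, it suffices to show that it converges to $\lambda'$ in probability.

For small $|\theta|$ we have $E_\ell[e^{\theta H}]=\exp\{\ell(\lambda(\alpha)-\lambda(\alpha-\theta)+o(1))\}$. Differentiability and Chernoff's bound give $P_\ell(|H/\ell-\lambda'|>\varepsilon)\le e^{-c_\varepsilon\ell}$ for large $\ell$.

Now condition $P_t$ on the increments outside $I$. By \eqref{eq:cross}, $H=H_I+H_{[0,t]\setminus I}+O(\log\ell)$. By \eqref{eq:split}, $H_{[0,t]\setminus I}$ depends on the increments in $I$ only through the translation of $h_b^+$ by $X_I$. By \eqref{eq:Fourier}, this translation changes it by at most
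\[
C|X_I|\int|k|^{-3}e^{-\ell\omega(k)}\dd k\le CN_I/\sqrt\ell.
\]
So the conditional law of the increments in $I$ is proportional to $e^\Psi P_\ell$, with $|\Psi|\le C\log\ell+CN_I/\sqrt\ell$. Lemma \ref{L:jumps} and Jensen's inequality give $E_\ell[e^{2|\Psi|}]\le e^{C\sqrt\ell}$. By Cauchy--Schwarz, $P_t(|H_I/\ell-\lambda'|>\varepsilon)\le e^{C\sqrt\ell-c_\varepsilon\ell/2}$.
\end{proof}

We return to \eqref{eq:Delta}. In $d=4$, Laplace's method gives $D_u\sim16/(\pi^2\rho^3u^3)$. Cover the domain of integration by squares of side $\varepsilon r$. Lemma \ref{L:LLN} and the bound $w^\pm\le\gamma$ show that the mean of $\iint w^-w^+$ over each square is at most $(\lambda'^2+o(1))(\varepsilon r)^2$, uniformly as $r\to\infty$. Letting $\varepsilon\to0$ after $r\to\infty$,
\[
\alpha E_t|\Delta_{a,b}|\le(\beta+o(1))\int_0^\infty\!\!\int_0^\infty\frac{{\rm d}u\dd u'}{(r+u+u')^3}=\frac{\beta+o(1)}{2r}.
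\]
Since $|\Delta_{a,b}|\le C/(1+r)$, the same upper bound holds for $E_t[e^{\alpha\Delta_{a,b}}-1]$. Then \eqref{eq:varW} gives $\Var_t(W)\le(\beta+o(1))\ell^{-1}\log\ell$. \qed

\subsection{Proof of Proposition \ref{P:sharpX}}

Let
\[
v:=\limsup_{T\to\infty}\ \sup_{t\ge T,\ |I|=T}\ \frac{E_tx_I^2}{\varphi(T)^2}.
\]
Then $v\in(0,\infty)$ by Section \ref{S:order}. Fix a sequence of pairs $(t,I)$ that attains $v$, and fix $\theta\in(0,1)$. We will prove that $\beta v\le1/\theta$, which suffices. The idea is to bound the correlation of adjacent increments, at a random place and scale, from above by telescoping and from below by the Ising couplings.

Let $I'$ be $I$ with a piece of length $T/\log T$ removed from each end. Put $\ell_0:=T^\theta$ and $\ell_1:=T/\log^3T$. Choose $s$ uniformly in $I'$ and $\log\ell$ uniformly in $[\log\ell_0,\log\ell_1]$, independently of each other and of $X\sim P_t$. Write $\mathbf E$ for the joint expectation, and set
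\[
\zeta^T_u:=\sqrt{\frac{\log T}\ell}\,(x_{s+u\ell}-x_s),\qquad|u|\le\log^2T.
\]

\medskip\noindent\emph{Step 1: An upper bound on the correlation.} Let
\[
F(r):=\frac{\log T}{r|I'|}\int_{I'}E_t(x_{s'+r}-x_{s'})^2\dd s'.
\]
Uniformly for $r\in[\ell_0,2\ell_1]$,
\begin{equation}\label{eq:F}
v-o(1)\le F(r)\le v/\theta+o(1).
\end{equation}
The upper bound follows from the definition of $v$. For the lower bound, partition $I$ into the intervals $[s',s'+r]$ with $s'\in I'\cap(r_0+r\Z)$ and two end pieces. The end pieces have length $O(T/\log T)$, so their variances are $o(\varphi(T)^2)$. Apply \eqref{eq:subadd} and average over $r_0\in[0,r)$.

Expanding $(x_{s+\ell}-x_{s-\ell})^2$ gives $\mathbf E[\zeta^T_{-1}\zeta^T_1\,|\,\ell]=F(\ell)-F(2\ell)+O(\ell/T)$. The error comes from shifting the range of $s$ by $\ell$. Averaging over $\ell$,
\[
\mathbf E[\zeta^T_{-1}\zeta^T_1]=\frac1{\log(\ell_1/\ell_0)}\Big(\int_{\ell_0}^{2\ell_0}-\int_{\ell_1}^{2\ell_1}\Big)F(r)\frac{{\rm d}r}r+O(\log^{-3}T).
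\]
By \eqref{eq:F}, and since $\log(\ell_1/\ell_0)\sim(1-\theta)\log T$,
\begin{equation}\label{eq:corrupper}
\limsup\ \log T\cdot\mathbf E[\zeta^T_{-1}\zeta^T_1]\le\frac{v\log2}\theta.
\end{equation}

\medskip\noindent\emph{Step 2: The local limit is a mixture of Brownian motions.} By Proposition \ref{P:upper}, along a subsequence $\zeta^T$ converges in law, locally uniformly, to a continuous process $(\zeta_u)_{u\in\R}$. Second moments converge as well, and $\mathbf E\zeta_1^2\ge v$ by \eqref{eq:F}.

Shifting $s$ by a fixed multiple of $\ell$, or multiplying $\ell$ by a constant, changes the law of $(s,\ell)$ by $o(1)$ in total variation. So $\zeta$ has stationary increments, and $(\zeta_{cu})_u$ has the law of $(\sqrt c\,\zeta_u)_u$ for each $c>0$. Hence $\mathbf E(\zeta_u-\zeta_{u'})^2=|u-u'|\,\mathbf E\zeta_1^2$, and so $\mathbf E[\zeta_u\zeta_{u'}]=0$ for $u<0<u'$. Passing to the limit in Lemma \ref{L:Newman}, we get
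\[
\mathbf E[\zeta_{u'}f(\zeta_{u_1},\dots,\zeta_{u_n})]=0
\]
for bounded Lipschitz $f$ and $u_1,\dots,u_n<0<u'$. By stationarity, $\zeta$ is a continuous martingale in the filtration generated by its increments.

Let $A_u$ be its quadratic variation on $[0,u]$. By the ergodic theorem, $A_u/u$ converges almost surely as $u\to\infty$. By scaling, the law of $A_{cu}/(cu)-A_u/u$ does not depend on $u$, so this difference vanishes almost surely. By stationarity, the quadratic variation is then linear on all of $\R$, with a random slope $\Xi$. This slope is determined by the increments before any given time. By L\'evy's characterization, given $\Xi$, the process $\zeta$ is a two-sided Brownian motion with variance $\Xi$. Moreover $\mathbf E\,\Xi=\mathbf E\zeta_1^2\ge v$.

\medskip\noindent\emph{Step 3: A lower bound on the correlation.} Let $J$ be the coupling in \eqref{eq:neg} for the times $s-\ell<s<s+\ell$. Then
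\[
\mathbf E[\zeta^T_{-1}\zeta^T_1]\ge\mathbf E\big[|\zeta^T_{-1}\zeta^T_1|\tanh J\big].
\]
By Proposition \ref{P:upper}, $(X_{s+u\ell}-X_s)/\sqrt\ell\to0$ locally uniformly in $u$, in probability. By Lemma \ref{L:LLN}, the measures $w^\pm_{s+u\ell}\dd u$ converge vaguely in probability to $\lambda'\dd u$. By Skorohod's representation, we may assume that these limits and $\zeta^T\to\zeta$ hold almost surely.

Let $\mathsf e_\pm$ be the open excursion intervals of $\zeta$ that contain $\pm1$, taken to be empty if $\zeta_{\pm1}=0$. Let $K_\pm\subset\mathsf e_\pm$ be compact intervals containing $\pm1$. For large $T$, the sets $s+\ell K_\pm$ lie in the excursions of $x-x_s$ that contain $s\pm\ell$, and the hypotheses of Lemma \ref{L:psi} b) hold uniformly on them. We apply \eqref{eq:J}, change variables, and let $K_\pm$ increase to $\mathsf e_\pm$. This gives
\[
\liminf\ \log T\cdot\tanh J\ge\beta\int_{\mathsf e_-}\int_{\mathsf e_+}\frac{|\zeta_u\zeta_{u'}|}{(u'-u)^3}\dd u'\dd u.
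\]
For $u>0$, the reflection principle gives
\[
\mathbf E\big[|\zeta_1\zeta_u|;\,u\in\mathsf e_+\,\big|\,\Xi\big]=\mathbf E[\zeta_1\zeta_u\,|\,\Xi]=\Xi\,(u\wedge1).
\]
The same holds on the negative side, and the two sides are independent given $\Xi$. By Fatou's lemma,
\begin{align*}
\liminf\ \log T\cdot\mathbf E[\zeta^T_{-1}\zeta^T_1]&\ge\beta\,\mathbf E[\Xi^2]\int_0^\infty\!\!\int_0^\infty\frac{(u\wedge1)(u'\wedge1)}{(u+u')^3}\dd u\dd u'\\
&=\beta\,\mathbf E[\Xi^2]\int_0^1\!\!\int_0^1\frac{{\rm d}y\dd y'}{2(y+y')}\ \ge\ \beta v^2\log2.
\end{align*}
Comparing with \eqref{eq:corrupper} yields $\beta v\le1/\theta$. \qed

\begin{thebibliography}{DGRS12}

\bibitem[ADS17]{ADS17} S.~Athreya, A.~Drewitz and R.~Sun. Subdiffusivity of a random walk among a Poisson system of moving traps on $\Z$. \emph{Math. Phys. Anal. Geom.} 20, Art.~1, 2017.

\bibitem[ADS24]{ADS24} S.~Athreya, A.~Drewitz and R.~Sun. An invariance principle for a random walk among moving traps via thermodynamic formalism. arXiv:2401.10179.

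\bibitem[BSS25]{BSS25} V.~Betz, T.~Schmidt and M.~Sellke. Sub-diffusive regimes for long range self-interacting path measures. arXiv:2511.09472.

\bibitem[CDL24]{CDL24} L.~Coquille, P.~Dario and A.~Le Ny. Quantitative delocalisation for the Gaussian and $q$-SOS long-range chains. arXiv:2412.15782.

\bibitem[CP17]{CP17} O.~Cohen-Alloro and R.~Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. arXiv:1711.00259.

\bibitem[DGRS12]{DGRS12} A.~Drewitz, J.~G\"artner, A.~F.~Ram\'irez and R.~Sun. Survival probability of a random walk among a Poisson system of moving traps. In \emph{Probability in Complex Physical Systems}, 119--158. Springer, 2012.

\bibitem[DK95]{DK95} C.~Dress and W.~Krauth. Cluster algorithm for hard spheres and related systems. \emph{J. Phys. A} 28, L597--L601, 1995.

\bibitem[DV79]{DV79} M.~D.~Donsker and S.~R.~S.~Varadhan. On the number of distinct sites visited by a random walk. \emph{Comm. Pure Appl. Math.} 32, 721--747, 1979.

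\bibitem[FKG71]{FKG71} C.~M.~Fortuin, P.~W.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22, 89--103, 1971.

\bibitem[Gar23]{Ga23} C.~Garban. Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian. Preprint, 2023.

\bibitem[Jai26]{Ja26} P.~R.~Jain. Annealed survival probability of random walk in an inhomogeneous Poisson environment of mobile traps. arXiv:2609.04722.

\bibitem[KS68]{KS68} D.~G.~Kelly and S.~Sherman. General Griffiths' inequalities on correlations in Ising ferromagnets. \emph{J. Math. Phys.} 9, 466--484, 1968.

\bibitem[LL10]{LL10} G.~F.~Lawler and V.~Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

\bibitem[LP17]{LP17} G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

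\bibitem[New80]{Ne80} C.~M.~Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74, 119--128, 1980.

\bibitem[\"Oz19]{Oz19} M.~\"Oz. Subdiffusivity of Brownian motion among a Poissonian field of moving traps. \emph{ALEA} 16, 33--47, 2019.

\bibitem[Rio09]{Ri09} E.~Rio. Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.} 22, 146--163, 2009.

\bibitem[She05]{Sh05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.

\bibitem[Szn98]{Sz98} A.-S.~Sznitman. \emph{Brownian Motion, Obstacles and Random Media}. Springer, 1998.

\end{thebibliography}

\end{document}
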